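\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BG}{\mathbb G}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CR}{\mathcal R}
\newcommand{\oW}{\overline{\mathcal W}{}}
\newcommand{\oZ}{\mathring Z}
\newcommand{\fy}{\mathfrak y}
\newcommand{\bt}{\mathbf t}
\newcommand{\dl}{d\!\log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Tropical points of the Gaiotto--Witten superpotential]
{Tropical points of the Gaiotto--Witten superpotential\\ and positive bases for zastava and slices}
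\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finkelberg, Kuznetsov and Rybnikov expected the Gaiotto--Witten superpotential on
trigonometric zastava to be totally positive, and asked about its positive tropical
points. For every simple group we prove the positivity, after a necessary change of
phases. We show that the positive tropical points parametrize a basis, with
nonnegative structure constants, of the coordinate ring of a generalized affine
Grassmannian slice. All slices arise in this way, and zastava is a limiting case.
With further terms in the potential, the tropical points are the rigged configurations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zastava and the superpotential}\label{SS:zas}
Throughout, $G$ is a simply connected complex algebraic group with simple Lie algebra
$\mathfrak g$. Its simple coroots and roots are $\alpha_i$ and $\check\alpha_i$, $i\in I$.
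We normalize the invariant form so that a short coroot has square length $2$, and put
\[
d_i=\alpha_i\cdot\alpha_i/2,\qquad n_{ij}=-\langle\alpha_j,\check\alpha_i\rangle\quad(i\ne j).
\]
Thus $d_in_{ij}=d_jn_{ji}=-\alpha_i\cdot\alpha_j$. Fix $\alpha=\sum a_i\alpha_i$ with all
$a_i>0$. (If some $a_i$ vanish, omit these $i$ everywhere.)

The space $\oZ^\alpha$ of based rational curves of degree $\alpha$ in the flag variety of
$G$ is open in the affine zastava space $Z^\alpha$. Among the Pl\"ucker coordinates on
$Z^\alpha$ are a monic polynomial $Q_i(z)$ of degree $a_i$ and a polynomial $R_i(z)$ of
smaller degree, for each $i\in I$. Write $w_{i,r}$ for the roots of $Q_i$, and set
\[
y_{i,r}=R_i(w_{i,r}),\qquad \fy_{i,r}=y_{i,r}/Q_i'(w_{i,r}),\qquad q_i=Q_i(0).
\]
The open trigonometric zastava is the subset $U={}^\dagger\!\oZ^\alpha\subset\oZ^\alpha$
where no $q_i$ vanishes. The moments
\[
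h_{i,p}=\sum_r\fy_{i,r}w_{i,r}^p,\qquad p\in\BZ,
\]
are regular on $U$, being up to sign the Taylor coefficients of $R_i/Q_i$ at $\infty$ and
at $0$. Given polynomials $K_i(z)=\sum_p\kappa_{i,p}z^p$, put
\[
W_K=\sum_{i,r}\fy_{i,r}K_i(w_{i,r})=\sum_{i,p}\kappa_{i,p}h_{i,p}.
\]
Up to a constant, the Gaiotto--Witten superpotential~\cite{gw,bdf}, in the form used
in~\cite{fkr}, is $W_K-\log F_\alpha$. Here $F_\alpha$ is the equation of
$Z^\alpha\setminus\oZ^\alpha$.

Finkelberg, Kuznetsov and Rybnikov~\cite{fkr} identified $U$ with an open Richardson variety
in the affine flag variety and conjectured that it has a cluster structure. They end
in~\cite[5.6]{fkr} with an expectation, that the superpotential is totally positive in this
structure, and a problem, to study its positive integral tropical points in the spirit of
Goncharov and Shen~\cite{gs}. We treat both, for all $G$ and $\alpha$.

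\subsection{Theta functions}
By a theorem of Bao and Ye~\cite{by} on Richardson varieties, $\BC[U]$ is an upper cluster
algebra. Their seed admits a reddening sequence (Section~\ref{SS:clu}). We fix this cluster
structure, or any other one on $U$ with a reddening sequence. Then $\BC[U]$ has the basis of
theta functions of Gross, Hacking, Keel and Kontsevich~\cite{ghkk}.

\begin{Thm}\label{T:pos}
There are complex numbers $\gamma_i,\delta_i$ of absolute value $1$ such that
$\gamma_i\delta_i^ph_{i,p}$ is a positive multiple of a theta function for all $i\in I$ and
$p\in\BZ$. Hence if $\kappa_{i,p}\in\gamma_i\delta_i^p\,\BR_{\ge0}$ for all $i,p$, then $W_K$
is a Laurent polynomial with nonnegative coefficients in every cluster.
\end{Thm}

The phases cannot be dropped, already for $SL_3$; see Remark~\ref{R:signs}.

\subsection{Tropical points}\label{SS:trop}
The field $\BC(U)$ consists of the rational functions of $w_{i,r},\fy_{i,r}$ that are
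invariant under $S_\alpha=\prod S_{a_i}$. Assign a rational weight to each of these variables.
Taking the least weight of a monomial in a polynomial defines a valuation. Its restriction
$\xi$ to $\BC(U)$ is called a \emph{tropical point}. We record it by the numbers
\[
\ell_{i,r}=d_i\,\xi(w_{i,r}),\qquad e_{i,r}=d_i\,\xi(\fy_{i,r}),
\]
taken up to $S_\alpha$. For example,
\begin{equation}\label{E:htrop}
d_i\,\xi(h_{i,p})=\min_r\,(e_{i,r}+p\,\ell_{i,r}).
\end{equation}
Let $\BT$ be the set of tropical points with all $\ell_{i,r},e_{i,r}\in\BZ$. For simply laced
$G$ this is the usual set of integral tropical points. In general it is the dual integral
structure with respect to a symplectic form (Lemma~\ref{L:chart}).

Let $\ord_{i,p}$ be the tropical point that gives weight $1$ to $w_{i,1}$, weight $p$ to
$\fy_{i,1}$, and weight $0$ to all other variables. We also use two kinds of gradings on
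$\BC[U]$. The grading $\deg_i$ is the degree in the $\fy_{i,r}$ and comes from the Cartan
torus. The grading $\deg$ is the total degree in all $w$ and $\fy$ and comes from rescaling
$z$. Our main result is the following duality.

\begin{Thm}\label{T:main}
There is a bijection $\xi\mapsto\theta_\xi$ from $\BT$ onto the theta basis of $\BC[U]$ such that
\begin{equation}\label{E:main}
\ord_{i,p}(\theta_\xi)=d_i\,\xi(h_{i,p})\qquad\text{for all }i\in I,\ p\in\BZ.
\end{equation}
Each $\theta_\xi$ is homogeneous, with $\deg_i\theta_\xi=\sum_r\ell_{i,r}$ and
\begin{equation}\label{E:deg}
\deg\theta_\xi=\sum_{i,r}e_{i,r}+\frac12\sum_{(i,r),(j,s)}(\alpha_i\cdot\alpha_j)
\min\Big(\frac{\ell_{i,r}}{d_i},\frac{\ell_{j,s}}{d_j}\Big).
\end{equation}
\end{Thm}

The bijection is the usual parametrization of theta functions, read through a symplectic form
and composed with an explicit involution of $U$ (Section~\ref{SS:proofmain}).

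Now let $\lambda$ be a dominant coweight of the adjoint group, $l_i=\langle\lambda,\check\alpha_i\rangle$,
and $\mu=\lambda-\alpha$. We do not assume that $\mu$ is dominant. Write $\lambda^*=-w_0\lambda$.
The generalized affine Grassmannian slice $\oW^{\lambda^*}_{\mu^*}$ of~\cite{bfn}, which is the
homological Coulomb branch of a framed quiver gauge theory~\cite{bfn,nw}, contains $U$ as an
open subset.

\begin{Thm}\label{T:slices}
\textup{(a)} Let $\deg K_i=l_i$ and $K_i(0)\ne0$ for all $i$. Then
$\{\theta_\xi:\xi\in\BT,\ \xi(W_K)\ge0\}$ is a basis of $\BC[\oW^{\lambda^*}_{\mu^*}]$.

\textup{(b)} The set $\{\theta_\xi:\xi\in\BT,\ \xi(h_{i,p})\ge0\text{ for all }i\in I,\ p\ge0\}$
is a basis of $\BC[Z^\alpha]$.

\textup{(c)} These bases have nonnegative integral structure constants. Each is indexed by the
lattice points of a convex rational polyhedral cone, and the corresponding variety has a flat
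degeneration to the affine toric variety of this cone.
\end{Thm}

So the superpotential with $\deg K_i=l_i$ is mirror to the slice in the sense of~\cite{gs,ghkk}.
A single basis of $\BC[U]$ serves all $\lambda$ at once.

\subsection{Earlier work}
The method of cutting out a basis by a tropicalized potential is that of~\cite{gs,ghkk}. We rely
on the valuative independence and reciprocity theorems of Cheung, Magee, Mandel and
Muller~\cite{cmmm}, which were designed for this purpose. What has to be done here is to identify
the potential. We do so without constructing any mutations. The key point is that a regular function
which is a monomial on \emph{some} open torus, not known to be a cluster torus, is a multiple of a
theta function, and its tropical point can be read from its Hamiltonian flow.

For simply laced $G$, mirror symmetry between the slices and $U$ with a potential of this shape was
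proposed by Aganagic~\cite{a}; Floer-theoretic results are proved in~\cite{adlsz}. In the same types
$U$ is a $K$-theoretic Coulomb branch. Schrader and Shapiro~\cite{ss} gave it a cluster structure
whose initial variables are minuscule monopole operators, so Theorem~\ref{T:pos} is close to their
work in this case. Cautis and Williams~\cite{cw} constructed positive bases for $K$-theoretic Coulomb
branches from coherent sheaves. For $SL_2$ the positivity is in~\cite{fkr} and rests on~\cite{gsv}.
The graded dimensions that follow from Theorem~\ref{T:slices} are known: they are given by the monopole
formula~\cite{chz,bfn,nw}. As far as we know, the duality~\eqref{E:main} and the bases of
Theorem~\ref{T:slices} are new.

We do not prove that the $h_{i,p}$ are cluster monomials, nor that the shifts of~\cite[5.4]{fkr} are
compositions of mutations. Our mirror statement concerns functions and not categories.

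\subsection{Contents}
Section~\ref{S:charts} studies arbitrary open tori in $U$. Section~\ref{S:stiel} constructs such tori
from continued fractions and computes the Hamiltonian flow of a moment. Theorems~\ref{T:pos}
and~\ref{T:main} are proved in Section~\ref{S:theta}, and Theorem~\ref{T:slices} in
Section~\ref{S:slices}. Section~\ref{S:rigged} expresses the multiplicities in tensor products of
Kirillov--Reshetikhin modules as numbers of tropical points in convex polytopes.

\section{Open tori and tropical points}\label{S:charts}

\subsection{Symplectic forms}\label{SS:forms}
Let $\Omega=\bigwedge_{i,r}\dl y_{i,r}\wedge\dl w_{i,r}$. This form is unchanged if each $y_{i,r}$ is
multiplied by a nonzero rational function of the $w$'s. For a total order $\prec$ on $I$ put
\[
y^\prec_{i,r}=y_{i,r}\prod_{j\prec i}Q_j(w_{i,r})^{-n_{ij}},\qquad
\sigma_\prec=\sum_{i,r}d_i\,\dl y^\prec_{i,r}\wedge\dl w_{i,r}.
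\]
We have $\dl(w-w')\wedge\dl(w'/w)=\dl w\wedge\dl w'$. So if $\prec'$ is obtained from $\prec$ by
moving $i$ to the first place, then
\begin{equation}\label{E:order}
\sigma_\prec=\sigma_{\prec'}+\sum_{j\prec i}d_jn_{ji}\,\dl q_i\wedge\dl q_j.
\end{equation}
Hence any two of the forms $\sigma_\prec$ differ by a regular form on $U$.

The variety $U$ is smooth and affine, and carries the trigonometric symplectic form
of~\cite[Proposition 3.19, Corollary 3.23]{fkr}. The formulas given there say that this form is a
constant multiple of the sum of the $\sigma_\prec$ for two opposite orders. Its top power is a multiple
of $\Omega$. Therefore $\Omega$ is regular and nowhere zero on $U$, and every $\sigma_\prec$ is a
symplectic form on $U$.

We fix an order $\prec$ and write $\sigma=\sigma_\prec$. Its Poisson bracket is normalized by
\[
\{\log w_{i,r},\log y^\prec_{i,r}\}=1/d_i,
\]
the other brackets of these coordinates being zero. By~\cite[Theorem 1.6(2)]{bdf}, the function
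$F=\prod_{i,r}(y^\prec_{i,r})^{d_i}$ is a multiple of $F_\alpha$, so it is invertible on $U$.

\subsection{Charts}
A \emph{chart} is an open embedding of an algebraic torus $T$ into $U$. Let $M$ and $N$ be its lattices
of characters and cocharacters. For $n\in N_\BQ$ let $\val_n$ be the toric valuation
\[
\val_n\Big(\sum c_mx^m\Big)=\min\{\langle n,m\rangle:c_m\ne0\}.
\]

\begin{Lem}\label{L:chart}
Let $T$ be a chart.

\textup{(a)} The forms $\Omega$ and $\sigma$ are translation invariant on $T$.

\textup{(b)} The tropical points are exactly the valuations $\val_n$, $n\in N_\BQ$.

\textup{(c)} There is a skew-symmetric isomorphism $H\colon M_\BQ\to N_\BQ$ with
$\{\log x^m,\log x^{m'}\}=\langle Hm,m'\rangle$. The map $m\mapsto\val_{Hm}$ is a bijection from $M$ onto $\BT$.
\end{Lem}

\begin{proof}
Let $\widehat T$ be the torus with coordinates $\hat x=(w_{i,r},y^\prec_{i,r})$. Its function field is a
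Galois extension of $\BC(U)$ with group $S_\alpha$.

(a) Both forms are combinations of products of logarithmic differentials on $\widehat T$. So they have at
most logarithmic poles along every divisorial valuation of $\BC(\widehat T)$. In characteristic $0$ this
property descends along a finite extension. Now expand the forms in terms of logarithmic differentials of
coordinates on $T$. The coefficients are Laurent polynomials on which every toric valuation is nonnegative.
Hence they are constant.

(b) Call a divisorial valuation \emph{polar} if $\Omega$ has a pole along it. For an invariant volume form
on a torus, the polar valuations are the toric ones~\cite[Lemma 1.8]{ghk}. If a divisor $\widehat E$ lies
over $E$ with ramification index $k$, then
\[
\ord_{\widehat E}\Omega+1=k\,(\ord_E\Omega+1).
\]
So the polar valuations of $\BC(U)$ are, up to scaling, the restrictions of those of $\BC(\widehat T)$. By (a)
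the former are the toric valuations of $T$. The latter are the monomial valuations in any of the coordinate
systems $(w,y^\prec)$, $(w,y)$, $(w,\fy)$, since these give the same $\Omega$. This proves (b).

(c) Let $x_k$ be coordinates on $T$. The space of toric valuations $\xi$ of $\widehat T$ is covered by
finitely many closed cones, in the interior of each of which
\[
x_k=c_k\hat x^{A_k}(1+\phi_k),\qquad c_k\in\BC^\times,\quad\xi(\phi_k)>0 .
\]
On such a closed cone the restriction of $\xi$ to $\BC(U)$ is $\val_{A\xi}$, where $A$ is the integer matrix
with rows $A_k$. In the interior, $\dl x_k-\dl\hat x^{A_k}$ has coefficients of positive valuation. Hence $A$
pulls the constant form $\sigma|_T$ back to the constant form $\sigma|_{\widehat T}$. In particular $\det A\ne0$.

For $\xi$ in a dense open subcone the stabilizer in $S_\alpha$ is trivial. Then $\xi$ has the same value group
on both fields, so $\xi$ is an integer vector if and only if $A\xi$ is. The lattice points of an open cone
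generate the lattice, so $A$ is invertible over $\BZ$.

It follows that $\sigma|_T$ is integral and nondegenerate, which gives $H$. Moreover,
$H(M)=\{n:\sigma(n,N)\subset\BZ\}$, and this condition can be checked on $\widehat T$. There it says that all
$d_i\xi(w_{i,r})$ and $d_i\xi(y^\prec_{i,r})$ are integers. Finally, the value of $\xi$ on a difference of two
roots is the smaller of its values on the roots, and $d_in_{ij}=d_jn_{ji}$. So once all $\ell_{i,r}$ are
integers, $d_i\xi(y^\prec_{i,r})\equiv e_{i,r}\pmod\BZ$.
\end{proof}

For $m\in M$ we write $m^\pm=\val_{\pm Hm}$. If a function $f$ equals $cx^m$ on a chart, with $c\in\BC^\times$,
we call it a \emph{monomial} there and write $f^\pm=m^\pm$.

\begin{Lem}\label{L:two}
Let $f,g\in\BC[U]$ be monomials on two possibly different charts. Then $g^+(f)=f^-(g)$.
\end{Lem}

\begin{proof}
Put $\phi=\{g,f\}/(gf)$. Let $S$ be the set of $c\in\BC$ such that $\xi(\phi-c)>0$ for some tropical point
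$\xi$, where $\xi(0)=\infty$. On the chart of $g$, let $m_0$ be the exponent of $g$ and write $f=\sum c_mx^m$. Then
\[
\phi-c=\frac{\sum c_m\big(\langle Hm_0,m\rangle-c\big)x^m}{\sum c_mx^m}.
\]
So $\val_n(\phi-c)>0$ if and only if $Hm_0$ equals $c$ on the whole face of the Newton polytope of $f$ where
$n$ is minimal. By Lemma~\ref{L:chart}(b), $S$ is the set of values of $Hm_0$ at the vertices of this polytope.
Thus $\min S=g^+(f)$. Since $\phi=-\{f,g\}/(fg)$, the same argument on the chart of $f$ gives $\min S=f^-(g)$.
\end{proof}

\section{Continued fractions}\label{S:stiel}

\subsection{The case of $SL_2$}\label{SS:sl2}
Let $\CR_a$ be the variety $U$ for $SL_2$ and degree $a$. It consists of the coprime pairs $(Q,R)$ with $Q$ monic
of degree $a$, $\deg R<a$ and $Q(0)\ne0$. We put $\CR_0=\{(1,0)\}$. One step of the Stieltjes continued
fraction is the morphism
\begin{equation}\label{E:step}
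\BG_m^2\times\CR_{a-1}\to\CR_a,\qquad (c_0,c_1,\bar Q,\bar R)\mapsto(zP-c_1\bar Q,\ c_0P),
\qquad P=\bar Q-\bar R .
\end{equation}
It is well defined because $P$ and $\bar Q$ are coprime and $\bar Q(0)\ne0$. It is injective: $R$ determines
$c_0$ and $P$, and then $zP-Q$ determines $c_1$ and $\bar Q$. Both sides are smooth of dimension $2a$, so it is
an open embedding.

Iterating, we obtain the \emph{Stieltjes chart} of $\CR_a$, with coordinates $c_0,\dots,c_{2a-1}$. Expanding
$R/Q$ at infinity gives
\begin{equation}\label{E:moments}
h_0=c_0,\qquad h_1=c_0c_1,\qquad h_2=c_0c_1(c_1+c_2),
\end{equation}
where $c_2=0$ if $a=1$.

\begin{Lem}\label{L:flow}
Equip $\CR_a$ with the bracket $\{\log w_r,\log y_r\}=1$. Then the derivation
$\partial=\{\,\cdot\,,\log h_0\}$ equals $c_1\,\partial/\partial c_1$. After renumbering the roots, the orders
of $(w_r,y_r)$ along $c_1=0$ are $(1,0)$ for $r=1$ and $(0,1)$ for $r>1$.
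\end{Lem}

\begin{proof}
We have $\partial w_r=w_r\fy_r/h_0$. Therefore
\[
\partial Q=-\frac{Q}{h_0}\sum_r\frac{w_r\fy_r}{z-w_r}=Q-\frac{zR}{h_0}=-c_1\bar Q.
\]
The function $h_0$ is the top coefficient of the polynomial $R$ interpolating the values $y_r$ at the points
$w_r$. So its derivative in $w_r$, with the other coordinates fixed, is $-R'(w_r)/Q'(w_r)$. Hence
$\partial y_r=R'(w_r)\,\partial w_r$. This means that $\partial R$ vanishes at every $w_r$, so $\partial R=0$.
Comparing with~\eqref{E:step} gives the first claim.

At a general point of $c_1=0$ we have $Q=zP$, with simple roots and with $\bar Q(w_r)\ne0$ for all $r$. Let
$w_1$ be the root that vanishes there. The second claim follows from $w_ry_r=c_0c_1\bar Q(w_r)$ and $P(0)\ne0$.
\end{proof}

The next lemma is a case of the multiplication of zastava in~\cite[\S2]{bfn}.

\begin{Lem}\label{L:prod}
For every total order $\prec'$ on $I$ there is an open embedding $\prod_i\CR_{a_i}\to U$ under which the
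coordinates $(w_r,y_r)$ of the $i$-th factor become $(w_{i,r},y^{\prec'}_{i,r})$.
\end{Lem}

\begin{proof}
A point of $\oZ^\alpha$ is a system of nowhere vanishing polynomial maps from $\BA^1$ to the irreducible
modules $V_{\check\nu}$, satisfying the Pl\"ucker relations. The highest weight component must be monic of
degree $\langle\alpha,\check\nu\rangle$, and the other components must have smaller degree~\cite[2.2]{bdf}.

Let $(Q_i,\tilde R_i)\in\CR_{a_i}$. Complete this column to a matrix in $SL_2[z]$; this can be done
algebraically in $(Q_i,\tilde R_i)$. Let $g_i\in G[z]$ be its image under the $i$-th root homomorphism. In
terms of the root subgroups $x_{\pm i}$,
\[
g_i=x_{-i}(\tilde R_i/Q_i)\,\alpha_i(Q_i)\,x_i(*).
\]
Let $g$ be the product of the $g_i$ in the order $\prec'$. Since $x_i$ commutes with $x_{-j}$ for $j\ne i$, the
Gauss decomposition of $g$ is $g=n_-\cdot\prod\alpha_i(Q_i)\cdot n_+$, where
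\[
n_-=\prod_i x_{-i}\Big(\frac{\tilde R_i}{Q_i}\prod_{j\prec' i}Q_j^{n_{ij}}\Big).
\]
There is a unique factorization $n_-=n'n''$ in the lower unipotent subgroup with $n'$ polynomial in $z$ and
$n''(\infty)=1$. Applying $(n')^{-1}g$ to the highest weight vectors gives a point of $U$. Its coordinates are
the same $Q_i$, and
\[
R_i\equiv\tilde R_i\prod_{j\prec' i}Q_j^{n_{ij}}\pmod{Q_i}.
\]
So we have a birational morphism given by the required formulas. It pulls $\Omega$ back to the product of the
volume forms of the $\CR_{a_i}$, which vanishes nowhere. Hence it is \'etale, and therefore an open embedding.
\end{proof}

\subsection{An involution}\label{SS:inv}
The following automorphisms of $U$ fix all the $Q_j$:
\begin{itemize}
\item the Cartan involution $\iota\colon y_{j,s}\mapsto y_{j,s}^{-1}\prod_{k\ne j}Q_k(w_{j,s})^{n_{jk}}$,
see~\cite[Theorem 1.6(4)]{bdf};
\item for each $j$, the shift $y_{j,s}\mapsto w_{j,s}y_{j,s}$, see~\cite[5.4]{fkr};
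\item multiplication of each $R_j$ by a Laurent monomial in the $q_k$, using the action of the adjoint torus.
\end{itemize}
Composing them, we obtain an involution $\bt$ of $U$ that fixes the $Q_j$ and satisfies
\begin{equation}\label{E:twist}
\bt^*y^\prec_{j,s}=\frac{q_j}{w_{j,s}\,y_{j,s}}\prod_{k\succ j}\Big(\frac{Q_k(w_{j,s})}{q_k}\Big)^{n_{jk}}.
\end{equation}
It preserves $\Omega$ up to sign, so it permutes the tropical points.

\begin{Prop}\label{P:moment}
Let $i\in I$ and $p\in\BZ$.

\textup{(a)} There is a chart on which $h_{i,p}$ and $h_{i,p+1}$ are monomials. On it the function
$h_{i,p}h_{i,p+2}-h_{i,p+1}^2$ is either zero or a monomial not proportional to $h_{i,p+1}^2$.

\textup{(b)} For this chart, the tropical point $\nu=d_i\,h_{i,p}^-$ satisfies $\nu\circ\bt^*=\ord_{i,p}$.
\end{Prop}

\begin{proof}
Let $\prec'$ be obtained from $\prec$ by moving $i$ to the first place. Put
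\[
\tilde y_{i,r}=w_{i,r}^py_{i,r},\qquad
\tilde y_{j,s}=q_i^{n_{ji}}y^{\prec'}_{j,s}\quad(j\prec i),\qquad
\tilde y_{j,s}=y^{\prec'}_{j,s}\quad(j\succ i).
\]
The passage from $y^{\prec'}$ to $\tilde y$ is an automorphism of $\prod_j\CR_{a_j}$. So by Lemma~\ref{L:prod}
the coordinates $(w,\tilde y)$ identify an open subset of $U$ with $\prod_j\CR_{a_j}$. Take the product of the
Stieltjes charts. The moments $h_0,h_1,h_2$ of the $i$-th factor are $h_{i,p},h_{i,p+1},h_{i,p+2}$. Hence (a)
follows from~\eqref{E:moments}.

By~\eqref{E:order} we have $\sigma=\sum_{j,s}d_j\,\dl\tilde y_{j,s}\wedge\dl w_{j,s}$. By Lemma~\ref{L:flow},
$\nu$ is the order along the divisor $c_1=0$ of the $i$-th factor. So $\nu(w_{i,1})=\nu(q_i)=1$, while $\nu$
vanishes on the other roots, on the other $q_j$, and on all differences of roots. Furthermore,
\[
\nu(y_{i,1})=-p,\qquad \nu(y_{i,r})=1\ \ (r>1),\qquad
\nu(y_{j,s})=\begin{cases}-n_{ji},&j\prec i,\\0,&j\succ i.\end{cases}
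\]
Substituting in~\eqref{E:twist}, we find that $\nu\circ\bt^*$ equals $p$ on $y^\prec_{i,1}$ and $0$ on all other
$y^\prec_{j,s}$. It has the same values on the $\fy_{j,s}$, because it vanishes on differences of roots. This
proves (b).
\end{proof}

\section{Theta functions}\label{S:theta}

\subsection{Cluster structures}\label{SS:clu}
By a cluster structure on $U$ we mean an identification of $\BC[U]$ with a skew-symmetrizable upper cluster
algebra of geometric type, with the frozen variables inverted. We require that the exchange matrix have a
reddening sequence.

Such a structure exists. By~\cite[Proposition 4.3]{fkr}, $U$ is an open Richardson variety for the untwisted
affine Kac--Moody group of $G$. By~\cite[Theorem 1]{by}, the coordinate ring of an open Richardson variety of
any symmetrizable Kac--Moody group is an upper cluster algebra. The seed of~\cite{by} is obtained from the seed
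of a reduced word by mutations, freezings and deletions. The seed of a word has a reddening
sequence~\cite{sw}. The existence of a reddening sequence is preserved by mutation and by passing to a principal
submatrix~\cite{m,cl}. In finite type this argument appears in~\cite{ck}.

Fix a seed with variables $x_k$. Its torus $T$ is a chart, and so is the torus of any other seed. From now on
$M,N,H$ refer to $T$. Let $v_k\in N$ be the exponent of $x_k$. For mutable $k$ let $u_k\in M$ be the $k$-th
column of the extended exchange matrix, so that the mutated variable $x_k'$ is a monomial times $1+x^{u_k}$.
If $u_k=0$, then $x_k$ is invertible and we regard it as frozen.

\begin{Lem}\label{L:compat}
For mutable $k$ we have $Hu_k=\epsilon_kv_k$ with $\epsilon_k\in\BQ^\times$. The sign of $\epsilon_k$ is
constant on each connected component of the mutable part of the seed.
\end{Lem}

\begin{proof}
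Apply Lemma~\ref{L:chart} to $T$ and to the mutated torus. For $l\ne k$ it shows that
\[
\{\log(1+x^{u_k}),\log x_l\}=\{\log x^{u_k},\log x_l\}\,\frac{x^{u_k}}{1+x^{u_k}}
\]
is constant, and hence zero. So $Hu_k$ is a multiple of $v_k$, and it is nonzero because $H$ is invertible.
Skew-symmetry of $H$ gives $\epsilon_k\langle v_k,u_l\rangle=-\epsilon_l\langle v_l,u_k\rangle$. For adjacent
$k,l$ these two entries of the exchange matrix have opposite signs, so $\epsilon_k\epsilon_l>0$.
\end{proof}

In particular the $u_k$ are linearly independent. Changing the sign of all $u_k$ in one component affects
neither the clusters nor the existence of a reddening sequence. We choose these signs so that all $\epsilon_k>0$.

\subsection{Known properties}\label{SS:known}
Let $\vartheta_m$, $m\in M$, be the theta functions of this seed, and let $\bar\vartheta_m$ be those of the seed
with columns $-u_k$. We use three theorems. The first two apply to both families.

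\smallskip
(T1) \cite[Theorem 0.3, Proposition 0.14]{ghkk}. Since the $u_k$ are independent and there is a reddening
sequence, the $\vartheta_m$ form a basis of $\BC[U]$. The structure constants are nonnegative integers, and so
are the Laurent coefficients of $\vartheta_m$ in every cluster. The function $x^{-m}\vartheta_m$ is a polynomial
in the $x^{u_k}$ with constant term $1$. It equals $1$ if $\langle v_k,m\rangle\ge0$ for all mutable $k$.

\smallskip
(T2) Valuative independence \cite[Theorem 1.1(1)]{cmmm}. For every $n\in N_\BQ$ and every finite linear combination,
\[
\val_n\Big(\sum c_m\vartheta_m\Big)=\min\{\val_n(\vartheta_m):c_m\ne0\}.
\]
By Lemma~\ref{L:chart}(b), this is a statement about all tropical points of $U$.

\smallskip
(T3) Theta reciprocity \cite[Theorem 1.1(2)]{cmmm}. For all $m,m'\in M$,
\[
(m')^-(\vartheta_m)=m^+(\bar\vartheta_{m'}).
\]

\smallskip
In~\cite{cmmm} the last identity is written as $\val_n(\vartheta_m)=\val_m(\vartheta^\vee_n)$. There
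$\vartheta^\vee$ belongs to the chiral dual seed, which has exponents $\epsilon_kv_k$ and normal vectors
$\epsilon_k^{-1}u_k$. By Lemma~\ref{L:compat}, the map $-H$ carries the seed $(-u_k,v_k)$ to this one. So it
carries $\bar\vartheta_{m'}$ to $\vartheta^\vee_{-Hm'}$, and (T3) follows from the skew-symmetry of $H$. Both sides
are homogeneous in $m$ and $m'$, so the choice among commensurable lattices plays no role.

\begin{Prop}\label{P:mono}
Let $f\in\BC[U]$ be a monomial on some chart $T'$. Then $f$ is a multiple of one of the $\vartheta_m$, and
\[
f^-(\vartheta_m)=m^+(f)\qquad\text{for all }m\in M.
\]
\end{Prop}

\begin{proof}
Write $f=\sum c_m\vartheta_m$, and let $c_m\ne0$. By (T2) we have $\xi(\vartheta_m)\ge\xi(f)$ for every tropical
point $\xi$. So $\vartheta_m/f$ is a Laurent polynomial on $T'$ on which all toric valuations of $T'$ are
nonnegative. It is therefore constant. This proves the first claim. In the same way, $f$ is a multiple of some
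$\bar\vartheta_{m'}$.

By (T3) we have $(m')^-(\vartheta_m)=m^+(f)$ for all $m$. It remains to show that $(m')^-=f^-$. Each $x_k$ is a
theta function by (T1). So the last identity and Lemma~\ref{L:two} give
\[
(m')^-(x_k)=x_k^+(f)=f^-(x_k).
\]
By Lemma~\ref{L:chart}(b), a tropical point is determined by its values on the $x_k$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:pos}}
Fix $i$. By Propositions~\ref{P:moment}(a) and~\ref{P:mono}, we have $h_{i,p}=C_p\vartheta_{m_p}$ with
$C_p\in\BC^\times$. Likewise $\vartheta_{m_p}^2$ is a multiple of a theta function, and by (T1) it equals
$\vartheta_{2m_p}$. The difference $h_{i,p-1}h_{i,p+1}-h_{i,p}^2$ is zero or a multiple of a different theta
function. Hence the coefficient of $\vartheta_{2m_p}$ in $\vartheta_{m_{p-1}}\vartheta_{m_{p+1}}$ is
\[
C_p^2/(C_{p-1}C_{p+1}).
\]
By (T1) this number is positive. So the numbers $|C_p|/C_p$ form a geometric progression $\gamma_i\delta_i^p$.
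The claim about $W_K$ now follows from (T1). \qed

\begin{Rem}\label{R:signs}
For $SL_3$ and $\alpha=\alpha_1+\alpha_2$ we have $h_{i,p}=y_iw_i^p$ and $y_1y_2=\pm F(w_1-w_2)$. Suppose that all
$h_{i,0}$ and $h_{i,1}$ were positive Laurent polynomials in some cluster. Then the units $w_1,w_2$ would be
distinct monomials with positive coefficients. So $y_1y_2$ would have two coefficients with negative ratio, which
is impossible.
\end{Rem}

\subsection{Proof of Theorem~\ref{T:main}}\label{SS:proofmain}
Call two functions \emph{equivalent} if every tropical point takes the same value on them. Distinct elements of a
basis satisfying (T2) are inequivalent. Otherwise they would have the same Newton polytope on $T$, and a linear
combination of them would lose a vertex, contradicting (T2).

Since $\bt$ permutes the tropical points, the basis $\{\bt^*\vartheta_m\}$ also satisfies (T2). Let $b$ belong to
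one of our two bases. Expand it in the other basis and then expand back. We find an element $b'$ of the other
basis such that each of $b,b'$ occurs in the expansion of the other. By (T2) they are equivalent. So equivalence
is a bijection between the two bases.

Let $\xi\in\BT$. By Lemma~\ref{L:chart}(c), $\xi=m^+$ for a unique $m\in M$. We define $\theta_\xi$ as the theta
function equivalent to $\bt^*\vartheta_m$. This is a bijection from $\BT$ onto the theta basis. By
Propositions~\ref{P:moment}(b) and~\ref{P:mono},
\[
\ord_{i,p}(\theta_\xi)=\ord_{i,p}(\bt^*\vartheta_m)=d_i\,h_{i,p}^-(\vartheta_m)=d_i\,\xi(h_{i,p}).
\]
This proves~\eqref{E:main}.

We turn to the degrees. A unit $g$ of $\BC[U]$ is a monomial in every cluster, so it involves only frozen
variables. By Lemma~\ref{L:compat} it Poisson commutes with all $x^{u_k}$. So (T1) gives
$\{\vartheta_m,\log g\}=\xi(g)\vartheta_m$. Take $g=F$ and $g=q_i$, and put
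\[
b_i=d_i\,\xi(q_i)=\sum_r\ell_{i,r}.
\]
We see that $\vartheta_m$, as a function of $(w,y^\prec)$, is homogeneous of degree $\xi(F)$ in the $w$'s and of
degree $-b_i$ in the $y^\prec_{i,r}$. In particular every theta function is homogeneous for $\deg$ and all $\deg_i$.

By~\eqref{E:twist}, $\deg_i(\bt^*y^\prec_{i,r})=\deg(\bt^*y^\prec_{i,r})=-1$. Therefore
\[
\deg_i(\bt^*\vartheta_m)=b_i,\qquad \deg(\bt^*\vartheta_m)=\xi(F)+\sum_ib_i .
\]
Equivalent homogeneous functions have the same degrees, since their leading monomials in $(w,\fy)$ at a general
tropical point are proportional. Finally, $y^\prec_{i,r}=\fy_{i,r}Q_i'(w_{i,r})\prod_{j\prec i}Q_j(w_{i,r})^{-n_{ij}}$
shows that $\xi(F)$ is the right side of~\eqref{E:deg} without the terms $(i,r)=(j,s)$. These terms add up to
$\sum b_i$. \qed

\section{Zastava and slices}\label{S:slices}

\subsection{The boundary divisors}\label{SS:bdry}
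Let $\BA^\alpha$ be the space of the polynomials $(Q_i)_{i\in I}$. We use the following facts; see~\cite{bf,bdf}
for zastava, and~\cite[\S2, \S3]{bfn} and~\cite{nw} for slices.

The varieties $Z^\alpha$ and $\oW^{\lambda^*}_{\mu^*}$ are irreducible, normal and affine. Their projections to
$\BA^\alpha$ have equidimensional fibers. The subset of $\oW^{\lambda^*}_{\mu^*}$ where no $q_i$ vanishes is $U$.
Every component of $Z^\alpha\setminus\oZ^\alpha$ dominates $\BA^\alpha$.

Now consider the locus where all roots are distinct and only $w_{i,1}$ may vanish, and order the roots. Over this
locus the factorization property describes both varieties. The zastava is the affine space with fiber coordinates
$y_{j,s}$. The slice has invertible coordinates $y_{j,s}$ for $(j,s)\ne(i,1)$, and two more coordinates $y_{i,1},y'$
with
\begin{equation}\label{E:klein}
y_{i,1}\,y'=w_{i,1}^{l_i}.
\end{equation}

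By equidimensionality, every divisor in the complement of $U$ is visible over one of these loci. On the slice, the
components of $w_{i,1}=0$ in~\eqref{E:klein} give the valuations $\ord_{i,0}$ and $\ord_{i,l_i}$, which coincide if
$l_i=0$. On zastava, the divisor $w_{i,1}=0$ gives $\ord_{i,0}$. The divisor $y_{i,1}=0$ gives
\[
\ord_{i,\infty}=\lim_{p\to+\infty}p^{-1}\ord_{i,p}.
\]
By normality, a function on $U$ extends to the slice, or to zastava, if and only if the corresponding valuations are
nonnegative on it.

\subsection{Proof of Theorem~\ref{T:slices}}
By Section~\ref{SS:bdry} and (T2), each of the two coordinate rings is spanned by the theta functions that it contains.

(a) By~\eqref{E:main} and~\eqref{E:htrop}, $\theta_\xi$ is regular on the slice if and only if
\[
e_{i,r}+\min(0,\,l_i\ell_{i,r})\ge0\qquad\text{for all }i,r.
\]
The left side is $d_i\,\xi(\fy_{i,r}K_i(w_{i,r}))$, because $\deg K_i=l_i$ and $K_i(0)\ne0$. These summands of $W_K$
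have no monomials in common. So the condition says that $\xi(W_K)\ge0$.

(b) In the same way, $\ord_{i,0}(\theta_\xi)=\min_re_{i,r}$ and $\ord_{i,\infty}(\theta_\xi)=\min_r\ell_{i,r}$.
By~\eqref{E:htrop}, both are nonnegative if and only if $\xi(h_{i,p})\ge0$ for all $p\ge0$.

(c) Positivity is part of (T1). The rest follows the argument of~\cite[\S8]{ghkk}. Let $\mathcal A$ be either ring.
By (T3), for each tropical point $\nu$ the function $m\mapsto\nu(\vartheta_m)$ is the minimum of finitely many rational
linear forms. Hence $\{m:\vartheta_m\in\mathcal A\}=C\cap M$ for a convex rational polyhedral cone $C$.

Choose $n_0\in N$ positive on all $u_k$. By (T1), $\vartheta_m\vartheta_{m'}$ is $\vartheta_{m+m'}$ plus a combination
of $\vartheta_{m''}$ with $\langle n_0,m''\rangle>\langle n_0,m+m'\rangle$. So the elements
\[
\tilde\vartheta_m=s^{-\langle n_0,m\rangle}\vartheta_m,\qquad m\in C\cap M,
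\]
form a basis of a $\BC[s]$-subalgebra $\tilde{\mathcal A}\subset\mathcal A[s^{\pm1}]$. Its fiber is $\mathcal A$ at
$s\ne0$, and $\BC[C\cap M]$ at $s=0$.

It remains to check that $\tilde{\mathcal A}$ is finitely generated. Let $\phi(m)$ be the largest absolute value of an
exponent of a variable $x_k$ in $\vartheta_m$. This is a maximum of finitely many rational linear forms, and each set
$\{\phi\le b\}$ is finite. Choose finitely many generators $(m_j,b_j)$ of the monoid
\[
\{(m,b)\in(C\cap M)\times\BZ:\phi(m)\le b\}.
\]
Write $(m,b)$ as a sum of generators. By (T2), the corresponding product of the $\tilde\vartheta_{m_j}$ is
$\tilde\vartheta_m$ plus a $\BC[s]$-combination of $\tilde\vartheta_{m''}$ with $\phi(m'')\le b$ and
$\langle n_0,m''\rangle>\langle n_0,m\rangle$. Descending induction on $\langle n_0,m\rangle$ shows that the
$\tilde\vartheta_{m_j}$ generate $\tilde{\mathcal A}$ over $\BC[s]$. \qed

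\begin{Rem}\label{R:bundles}
The middle coefficients of the $K_i$ also have a meaning. For $0<p<l_i$ the valuations $\ord_{i,p}$ are those of the
exceptional curves in the minimal resolution of~\eqref{E:klein}. Let $X\supset U$ be any normal variety whose divisors
outside $U$ are $D_{i,p}$, $0\le p\le l_i$, with valuations $\ord_{i,p}$. By (T2) and~\eqref{E:main}, the sections of
$\mathcal O_X(\sum k_{i,p}D_{i,p})$ have the basis
\[
\{\theta_\xi:\ d_i\,\xi(h_{i,p})+k_{i,p}\ge0\ \text{ for all }i\in I,\ 0\le p\le l_i\}.
\]
These are the positive tropical points of $W_K$ when $\kappa_{i,p}$ is given the weight $k_{i,p}/d_i$.
\end{Rem}

\section{Rigged configurations}\label{S:rigged}

\subsection{The fermionic formula}
In~\cite{gs} the positive tropical points count tensor product multiplicities. The same happens here, for the
Kirillov--Reshetikhin modules $W^{(i)}_k$ of the quantum loop algebra of $\mathfrak g$.

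Fix $i_1,\dots,i_L\in I$ and integers $0\le k_1\le\dots\le k_L$. Let $\check\omega_i$ be the fundamental weights, and let
$\check\nu=\sum_nk_n\check\omega_{i_n}-\sum_ib_i\check\alpha_i$ be dominant. A \emph{rigged configuration} of weight
$\check\nu$ consists, for each $i$, of a multiset of pairs of integers $(\ell_{i,r},J_{i,r})$ such that
\[
\ell_{i,r}>0,\qquad \sum_r\ell_{i,r}=b_i,\qquad 0\le J_{i,r}\le P_i(\ell_{i,r}).
\]
Here
\[
P_i(\ell)=\sum_{n:\,i_n=i}\min(\ell,k_n)-\sum_{j,s}(\alpha_i\cdot\alpha_j)
\min\Big(\frac{\ell}{d_i},\frac{\ell_{j,s}}{d_j}\Big).
\]
As a function of real $\ell\ge0$, $P_i$ is concave between consecutive $\ell_{i,r}$. It vanishes at $0$ and tends to
$\langle\alpha_i,\check\nu\rangle\ge0$ at infinity. So for a rigged configuration it is nonnegative everywhere.

The number of rigged configurations of weight $\check\nu$ is the multiplicity of $V_{\check\nu}$ in the restriction of
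$\bigotimes_nW^{(i_n)}_{k_n}$ to $U_q(\mathfrak g)$. This is the conjecture of Kirillov and Reshetikhin~\cite{kr}, proved
by the combined results of~\cite{hkoty,n,h,dk}.

Let $l_i$ be the number of $n$ with $i_n=i$, and define $\lambda$ by $\langle\lambda,\check\alpha_i\rangle=l_i$. Choose
$\alpha$ so that $\alpha-\lambda$ is a nonnegative rational combination of simple coroots. For $0\le p\le l_i$ let
$k_{i,p}$ be the sum of the $l_i-p$ smallest $k_n$ with $i_n=i$.

\begin{Thm}\label{T:rigged}
The rigged configurations of weight $\check\nu$ are in bijection with the points $\xi\in\BT$ such that, for all $i\in I$
and $0\le p\le l_i$,
\[
d_i\,\xi(h_{i,p})+k_{i,p}\ge0,\qquad \xi(\iota^*h_{i,-2})\ge0,\qquad
\xi\Big(\sum_rw_{i,r}\Big)\ge0,\qquad d_i\,\xi(q_i)=b_i .
\]
On any chart these conditions define a convex rational polyhedral cone in the variables $(\xi,k_n,b_i)$. Thus the
multiplicities, for fixed $i_1,\dots,i_L$, are the numbers of lattice points in the sections of one convex cone.
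\end{Thm}

\begin{proof}
Put $J_{i,r}=d_i\,\xi(w_{i,r}^{-2}\,\iota^*\fy_{i,r})$. We have
\[
\fy_{i,r}\cdot w_{i,r}^{-2}\,\iota^*\fy_{i,r}=\big(w_{i,r}Q_i'(w_{i,r})\big)^{-2}\prod_{j\ne i}Q_j(w_{i,r})^{n_{ij}}.
\]
Applying $d_i\xi$ gives
\[
e_{i,r}+J_{i,r}=P_i(\ell_{i,r})-\sum_{n:\,i_n=i}\min(\ell_{i,r},k_n).
\]
So a point of $\BT$ is the same as a multiset of $a_i$ pairs of integers $(\ell_{i,r},J_{i,r})$ for each $i$.

Since $\min_p(k_{i,p}+p\ell)=\sum_{i_n=i}\min(\ell,k_n)$, formula~\eqref{E:htrop} turns the first condition into
$J_{i,r}\le P_i(\ell_{i,r})$. The other three say that $J_{i,r}\ge0$, $\ell_{i,r}\ge0$ and $\sum_r\ell_{i,r}=b_i$. A pair
with $\ell_{i,r}=0$ must be $(0,0)$. Deleting these pairs, we obtain exactly the rigged configurations with at most $a_i$
pairs for each $i$.

This bound is automatic. Suppose that a rigged configuration has $a_i'$ pairs for each $i$, and put
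$\alpha'=\sum a_i'\alpha_i$. The slope of $P_i$ at $0$ is $\langle\lambda-\alpha',\check\alpha_i\rangle$, and it is
nonnegative because $P_i\ge0$. So $\lambda-\alpha'$ is dominant, and hence a nonnegative rational combination of simple
coroots. Therefore $a_i'\le a_i$.

Finally, on a chart $\BT$ is a lattice by Lemma~\ref{L:chart}(c). For a regular function $f$, the value $\xi(f)$ is a minimum
of linear forms in $\xi$. For the unit $q_i$ it is linear. The $k_{i,p}$ are linear in the ordered $k_n$. This gives the last claim.
\end{proof}

In type $A$, a tropical formula for the lengths $\ell_{i,r}$ in terms of minors in a loop group was proposed by Lam,
Pylyavskyy and Sakamoto~\cite{lps}.

\end{document}
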